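\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathrm E}
\newcommand{\rmP}{\mathrm P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\one}{\mathbf 1}

\title{Characteristic functions of random variables\\ with stationary digits in a real base}
\author{Claude}
\date{Autonomous unpublished manuscript}

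\begin{document}
\maketitle

\begin{abstract}
Let $\beta>1$ be real and let $X=\sum_{n\ge1}X_n\beta^{-n}$, where the digits $X_n$ form a stationary ergodic process in a finite set of integers, with positive entropy in base $\beta$. We prove that the law of every such $X$ is a Rajchman measure if and only if no power of $\beta$ is a Pisot or Salem number. In every base, we show that the characteristic function of $X$ can be large only near frequencies which, up to a fixed factor, are sums of boundedly many signed powers of $\beta$. For an integer base $q$ this determines exactly which sequences of integer multipliers send all ergodic $\times q$-invariant measures of positive entropy to Lebesgue measure in the limit. The powers of an integer multiplicatively independent of $q$ form such a sequence, which answers a question of Johnson and Rudolph.
\end{abstract}

\section{Introduction}

Fix a real number $\beta>1$ and an integer $q\ge2$, and let
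\begin{equation}\label{e:X}
X:=\sum_{n=1}^\infty X_n\beta^{-n},
\end{equation}
where $\{X_n\}_{n\ge1}$ is a stationary process with values in $\{0,\ldots,q-1\}$. We write $F$ for the cumulative distribution function of $X$, $\dd F$ for its law, and $f(t):=\E\,\mathrm e^{itX}$ for its characteristic function. The law is a \emph{Rajchman measure} if $f(t)\to0$ as $|t|\to\infty$. This paper describes the behavior of $f$ at infinity when the digits have positive entropy. No independence or mixing is assumed.

\subsection{Background}

Cornean, Herbst, M\o ller, St\o ttrup and S\o rensen \cite{CHMSS} studied the case $\beta=q$. They characterized stationarity through $F$ and through $f$, and showed that the only Rajchman law which arises is the uniform one. They proposed stationary digits in a non-integer base as a subject for further study.

For independent identically distributed (IID) digits, $f$ is an infinite product and the Rajchman property is well understood. A real algebraic integer greater than $1$ is a \emph{Pisot number} if its other conjugates lie in the open unit disc; this includes the integers $2,3,\ldots$. It is a \emph{Salem number} if they lie in the closed unit disc and at least one lies on the circle. Erd\H os \cite{Erdos} and Salem \cite{Salem} proved that for fair binary digits, $\dd F$ fails to be Rajchman exactly when $\beta$ is a Pisot number other than $2$. Extensions to other self-similar and self-affine measures are found in \cite{Bremont,FengYi}, and Grabner \cite{Grabner} treated certain dependent digits in Pisot bases. A general stationary process has no product formula. Even with positive entropy, each finite block of digits may be determined by the digits outside it \cite{OW}.

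In an integer base the natural question is along which sequences $f$ decays. Let $T_c$ denote multiplication by $c$ on $\R/\Z$, and let $p,q\ge2$ be multiplicatively independent integers. Furstenberg conjectured that $T_{p^n}\mu$ tends to Lebesgue measure for every non-atomic $T_q$-invariant probability measure $\mu$. He also conjectured that $T_{p^n}(Y)$ tends to the whole circle for every infinite closed $T_q$-invariant set $Y$. These are (C3) and (C1) in \cite{Lyons23}. Lyons \cite{LyonsMix} proved the first for IID digits. For ergodic $\mu$ of positive entropy, Johnson and Rudolph \cite{JR} obtained convergence outside a set of $n$ of Banach density zero, and asked whether this exceptional set can be removed. The pointwise theorems of Host \cite{Host} and Hochman and Shmerkin \cite{HS} also involve an average over $n$. Badea and Grivaux \cite{BG} disproved (C3) by showing that it fails for a Baire generic invariant measure. A generic measure has zero entropy, so their result does not decide the case considered by Johnson and Rudolph.

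\subsection{Our results}

Theorem~\ref{t:base} is the counterpart of the Erd\H os--Salem theorem for stationary digits of positive entropy. The exceptional bases turn out to be the roots of Pisot numbers and of Salem numbers. Theorem~\ref{t:large} restricts the frequencies at which $f$ can be large, in every base. Theorem~\ref{t:integer} shows that this restriction is optimal in integer bases, and Corollary~\ref{c:JR} deduces (C3) in positive entropy and (C1) in positive dimension. Proposition~\ref{p:zero} explains what remains without an entropy assumption.

The proofs are collected in Section~\ref{s:proofs}. As in \cite{HS,Hochman}, we work with the law of $X$ conditioned on the past. The main new step, Lemma~\ref{l:erase}, shows that a failure of decay makes the fractional parts generated by long blocks of digits describable with almost no entropy. For algebraic $\beta$ we combine this with Liouville's inequality. For transcendental $\beta$ we combine it with a variant of the entropy inequality behind the recent proofs of the exact overlaps conjecture \cite{OpenAI,KK}. We include a proof of that variant.

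\subsection{Future work}

Our arguments give no rate of decay. In an exceptional base which is not itself a Pisot number, we do not determine which individual processes have a Rajchman law. Conjecture (C1) for sets of dimension zero is also outside the reach of the method.

\section{Main results}

\subsection{Characterization of the bases which force the Rajchman property}

Let $H$ denote Shannon entropy. For a finite set $\Lambda\subset\N$, write
\[
X_\Lambda:=(X_j)_{j\in\Lambda},\qquad W_\Lambda:=\sum_{j\in\Lambda}X_j\beta^{-j},
\]
and let $[n]:=\{1,\ldots,n\}$. By subadditivity, the limits
\[
h:=\lim_{n\to\infty}\frac{H(X_{[n]})}n,\qquad h_\beta:=\lim_{n\to\infty}\frac{H(W_{[n]})}n
\]
exist and equal the corresponding infima. We say that the process has \emph{positive entropy in base $\beta$} if $h_\beta>0$ for almost every ergodic component.

Always $h_\beta\le h$, with equality when distinct digit strings of the same length have distinct sums, for instance when $\beta\ge q$ or $\beta$ is transcendental. Since $H(\lfloor\beta^nX\rfloor)\le H(W_{[n]})+O(1)$, an ergodic process has $h_\beta>0$ whenever $\dd F$ has positive entropy dimension.

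\begin{theorem}\label{t:base}
Let $\beta>1$.
\begin{enumerate}
\item[{\rm(I)}] If no power $\beta^r$, $r\in\N$, is a Pisot or Salem number, then $\dd F$ is a Rajchman measure for every $q$ and every stationary process with positive entropy in base $\beta$.
\item[{\rm(II)}] If some power $\beta^r$ is a Pisot or Salem number, then there is a stationary ergodic process in $\{0,1\}$ with positive entropy in base $\beta$ for which $\dd F$ is not a Rajchman measure.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (I) covers all transcendental bases and all non-integer rational bases. Distinct greedy digit strings have distinct sums, so in the bases of part (I) every ergodic invariant measure of positive entropy for the map $x\mapsto\beta x\bmod1$ is a Rajchman measure. Part (II) shows that Salem numbers, which are not exceptional for IID digits, become exceptional once dependence is allowed.
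\end{remark}

\subsection{Characterization of the frequencies at which $f$ can be large}

For $t\in\R$, let $w_\beta(t)$ be the least $R\ge0$ for which there are signs and integers $n_1,\ldots,n_R\ge0$ with
\[
\big|t-(\pm\beta^{n_1}\pm\cdots\pm\beta^{n_R})\big|<1.
\]
If $\beta$ and $t$ are integers, this is the least number of signed powers of $\beta$ with sum $t$.

\begin{theorem}\label{t:large}
Let $\beta>1$, and suppose that the process has positive entropy in base $\beta$. For every $\delta>0$ there are $D,R\in\N$ such that for all $t\in\R$,
\[
|f(2\pi t)|\ge\delta\quad\Longrightarrow\quad w_\beta(Dt)\le R.
\]
\end{theorem}

When $\beta=q$, the laws of $X\bmod1$ are exactly the $T_q$-invariant probability measures $\mu$. The Fourier coefficients are $\hat\mu(n)=f(2\pi n)$, and $h_\beta$ is the entropy of $\mu$.

\begin{theorem}\label{t:integer}
For a sequence of integers $\{c_n\}_{n\ge1}$, the following are equivalent.
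\begin{enumerate}
\item[{\rm(I)}] $w_q(Dc_n)\to\infty$ for every $D\in\N$.
\item[{\rm(II)}] $T_{c_n}\mu$ converges weakly to Lebesgue measure for every ergodic $T_q$-invariant probability measure $\mu$ of positive entropy.
\item[{\rm(III)}] $\hat\mu(c_n)\to0$ for every such $\mu$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:JR}
Let $p,q\ge2$ be multiplicatively independent integers.
\begin{enumerate}
\item[{\rm(I)}] If $\mu$ is an ergodic $T_q$-invariant probability measure of positive entropy, then $T_{p^n}\mu$ converges weakly to Lebesgue measure as $n\to\infty$.
\item[{\rm(II)}] If $Y\subset\R/\Z$ is closed, $T_q(Y)\subset Y$, and $Y$ has positive Hausdorff dimension, then $T_{p^n}(Y)\to\R/\Z$ in the Hausdorff metric.
\end{enumerate}
\end{corollary}

\subsection{Stationarity without an entropy assumption}

The first part of the next proposition shows that positive entropy cannot be weakened to continuity of $F$ in Theorem~\ref{t:base}(I). The second identifies the bases in which, as in \cite{CHMSS}, no singular Rajchman law occurs. The proofs adapt arguments from \cite{BG} and from \cite{Bremont,Grabner}, respectively.

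\begin{proposition}\label{p:zero}
Let $\beta>1$.
\begin{enumerate}
\item[{\rm(I)}] There is a stationary ergodic process in $\{0,1\}$ for which $F$ is continuous and $\dd F$ is not a Rajchman measure.
\item[{\rm(II)}] If $\beta$ is a Pisot number, then every Rajchman law given by stationary digits has a bounded density. For every other $\beta$, some such law is singular.
\end{enumerate}
\end{proposition}

\section{Proofs and further results}\label{s:proofs}

Write $e(x):=\mathrm e^{2\pi ix}$, let $\|x\|$ be the distance from $x$ to $\Z$, and let $I(\cdot\,;\cdot)$ denote mutual information. We extend the process to a two-sided one, realized on its sequence space with the shift $\sigma$, so that $X_n\circ\sigma=X_{n+1}$. Let $\cP_m$ be the completed $\sigma$-algebra generated by $\{X_j\}_{j\le m}$, and let $\cT:=\bigcap_m\cP_m$. Then $\cT$ is shift invariant, and $H(X_{[N]}\mid\cP_0)=hN$.

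\subsection{Resonant frequencies}

In this and the next two subsections, the process is ergodic and $h_\beta>0$. Using a regular conditional law of $X$ given $\cP_0$, define
\[
g_t:=\E[e(tX)\mid\cP_0],\qquad G_t:=e(-tX)g_t,\qquad\phi(t):=\E|g_t|^2.
\]
The function $\phi$ is continuous, and $|f(2\pi t)|^2\le\phi(t)$. For $k\ge0$ we have $\beta^kX=\beta^kW_{[k]}+X\circ\sigma^k$, and hence
\begin{equation}\label{e:cond}
\E[e(t\beta^kX)\mid\cP_k]=e(t\beta^kX)\,G_t\circ\sigma^k.
\end{equation}
The orthogonal projection of this variable onto $L^2(\cP_0)$ is $g_{t\beta^k}$, so
\begin{equation}\label{e:pyth}
\big\|e(t\beta^kX)\,G_t\circ\sigma^k-g_{t\beta^k}\big\|_{L^2}^2=\phi(t)-\phi(t\beta^k).
\end{equation}
In particular, $\phi(t\beta^k)$ decreases to a limit $\phi_\infty(t)$. We call $\theta\ne0$ \emph{resonant} if $\phi_\infty(\theta)>0$. Most of our work goes into the following statement.

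\begin{proposition}\label{p:res}
If $\theta$ is resonant, then some power of $\beta$ is a Pisot or Salem number, and $\theta\in\Q(\beta)$.
\end{proposition}

Call $t\in\R$ \emph{readable on} $B\in\cT$ if for every $\eps>0$ there are a real random variable $u$ and $\cP_0$-measurable real random variables $y_m$ such that
\begin{equation}\label{e:read}
\E\big[(\one_B\circ\sigma^m)\,\|t\beta^mX-u\circ\sigma^m-y_m\|\big]\le\eps\qquad\text{for all large }m.
\end{equation}

\begin{lemma}\label{l:read}
\begin{enumerate}
\item[{\rm(I)}] The numbers readable on $B$ form an additive group. If $t$ is readable on $B$ and $j\in\Z$, then $t\beta^j$ is readable on $\sigma^{-j}B$.
\item[{\rm(II)}] The sets on which $t$ is readable are closed under countable unions and under taking subsets in $\cT$.
\item[{\rm(III)}] A resonant number is readable on a set of positive probability.
\end{enumerate}
\end{lemma}

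\begin{proof}
For (I), use the triangle inequality, and for the second assertion replace $u,y_m$ by $u\circ\sigma^j,y_{m+j}$.

In (II), the assertion about subsets is clear. For unions it then suffices, at the cost of an arbitrarily small error in \eqref{e:read}, to treat finitely many disjoint sets $B_i$. Take $u=\sum_i\one_{B_i}u_i$ and $y_m=\sum_i(\one_{B_i}\circ\sigma^m)y_{m,i}$. The latter is $\cP_0$-measurable because $B_i\in\cT$.

For (III), let $\theta$ be resonant and put
\[
\eps_K:=\big(\phi(\theta\beta^K)-\phi_\infty(\theta)\big)^{1/2},\qquad M_K:=|g_{\theta\beta^K}|\circ\sigma^{-K}.
\]
Write $G_{\theta\beta^K}\circ\sigma^{-K}=M_Ke(-u_K)$ and $g_{\theta\beta^m}=|g_{\theta\beta^m}|e(y_m)$, with $y_m$ measurable with respect to $\cP_0$. By \eqref{e:pyth}, for $m\ge K$,
\begin{equation}\label{e:phase}
\big\|(M_K\circ\sigma^m)\,e(\theta\beta^mX-u_K\circ\sigma^m-y_m)-M_m\circ\sigma^m\big\|_{L^2}\le\eps_K.
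\end{equation}
Thus $\|M_K-M_m\|_{L^2}\le\eps_K$. As $M_K$ is $\cP_{-K}$-measurable, it converges in $L^2$ to a $\cT$-measurable $M$ with $\E M^2=\phi_\infty(\theta)>0$. For $a,a'\ge0$ we have $|ae(x)-a'|\ge2a\|x\|$. So \eqref{e:phase} and $\|M_K-M\|_{L^2}\le\eps_K$ give
\[
\E\big[(M\circ\sigma^m)\,\|\theta\beta^mX-u_K\circ\sigma^m-y_m\|\big]\le\eps_K.
\]
Since $\eps_K\to0$, the number $\theta$ is readable on $\{M>c\}$ for each $c>0$.
\end{proof}

From now on, $\Lambda$ denotes a subset of $[N]$ which is a union of $b\ge1$ intervals of integers, and $\Lambda':=[N]\setminus\Lambda$. Constants called $K$ never depend on $N$, $b$ or $\Lambda$.

\begin{lemma}\label{l:erase}
Let $t$ be readable on $B$, and let $\eps>0$. There is a constant $K$ such that for all $N$ and $\Lambda$ there is a finite-valued random vector $z=(z_m)_{m\in\Lambda'}$ with
\[
H(z\mid\cP_0)\le\eps N+Kb
\]
and with $\|t\beta^mW_\Lambda-z_m\|\le\eps$ on $\sigma^{-m}B$ for every $m\in\Lambda'$.
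\end{lemma}

\begin{proof}
Fix an integer $Q\ge1/\eps$. For $\xi\in[0,1]$, let $\langle x\rangle_\xi:=\lfloor Qx+\xi\rfloor/Q\bmod1$. Then $\|x-\langle x\rangle_\xi\|\le\eps$, and the set of $\xi$ with $\langle x\rangle_\xi\ne\langle x'\rangle_\xi$ has measure at most $Q\|x-x'\|$. We take
\[
z_m:=(\one_B\circ\sigma^m)\,\langle t\beta^mW_\Lambda\rangle_\xi
\]
for a deterministic $\xi$ chosen below. Since $z$ is determined by $X_\Lambda$ and $\cP_0$,
\begin{equation}\label{e:two}
H(z\mid\cP_0)\le I(X_\Lambda;X_{\Lambda'}\mid\cP_0)+\sum_{m\in\Lambda'}H(z_m\mid\cP_0,X_{\Lambda'}).
\end{equation}
There is $K_1$ such that $H(X_{[n]})\le(h+\eps/2)n+K_1$ for all $n$. The sets $\Lambda$ and $\Lambda'$ together consist of at most $2b+1$ intervals, so
\[
I(X_\Lambda;X_{\Lambda'}\mid\cP_0)\le H(X_\Lambda)+H(X_{\Lambda'})-hN\le\eps N/2+K_1(2b+1).
\]

Let $\psi(x):=2\sqrt x+x\log Q$, and choose $\eta>0$ with $\psi(3Q\eta)\le\eps/2$. Approximating $u$ in probability, we find $J$ such that \eqref{e:read} holds with bound $2\eta$ for all $m\ge J$, with $u$ depending only on $X_{-J},\ldots,X_J$. We may also assume that $|t|\beta^{-J}X\le\eta$ always. Suppose that $\{m-J,\ldots,m+J\}\subset\Lambda'$. Then
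\[
x_m:=u\circ\sigma^m+y_m-t\beta^mW_{\Lambda'}
\]
is determined by $\cP_0$ and $X_{\Lambda'}$. Since $X=W_\Lambda+W_{\Lambda'}+\beta^{-N}X\circ\sigma^N$, we have
\[
\E\big[(\one_B\circ\sigma^m)\|t\beta^mW_\Lambda-x_m\|\big]\le3\eta.
\]
So the guess $(\one_B\circ\sigma^m)\langle x_m\rangle_\xi$ for $z_m$ is wrong with probability at most $3Q\eta$, on average over $\xi$. By Fano's inequality and the concavity of $\psi$, the $m$th summand in \eqref{e:two} has average at most $\eps/2$. There are at most $2J(b+1)$ other $m\in\Lambda'$, and each contributes at most $\log Q$. Some $\xi$ therefore gives the required bound.
\end{proof}

\subsection{Proof of Proposition~\ref{p:res} for algebraic $\beta$}

Let $\hgt$ be the absolute logarithmic Weil height. We use the standard inequalities
\begin{gather*}
\hgt(xy^{\pm1})\le\hgt x+\hgt y,\qquad\hgt(x\pm y)\le\hgt x+\hgt y+\log2,\\
\hgt P(x)\le(\deg P)\hgt x+\log\|P\|_1\quad(0\ne P\in\Z[x]),
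\end{gather*}
where $\|P\|_1$ is the sum of the moduli of the coefficients. We also use Liouville's inequality $|\log|x|_v|\le[\mathbb K:\Q]\hgt x$, valid for every nonzero $x$ in a number field $\mathbb K$ and every absolute value $|\cdot|_v$ extending a standard one on $\Q$. See \cite[Chapter~1]{BoGu}. The next lemma is a finite form of a classical argument of Pisot.

\begin{lemma}\label{l:pisot}
Let $\gamma>1$ be algebraic of degree $d$. There are $\eps_0,C>0$ with the following property. If $\xi\in\R$, $T\ge d$ is an integer, and $\|\xi\gamma^n\|\le\eps_0$ for $0\le n\le T$, then some $\alpha\in\Q(\gamma)$ satisfies
\[
\hgt\alpha\le C\log(2+|\xi|),\qquad|\xi-\alpha|\le C\gamma^{-T}.
\]
If moreover $\alpha\ne0$ and $\gamma$ is neither Pisot nor Salem, then $T\le C\log(2+|\xi|)$.
\end{lemma}

\begin{proof}
Let $P=\sum p_ix^i$ be the minimal polynomial of $\gamma$ over $\Z$, take $\eps_0<1/\|P\|_1$, and let $a_n$ be the integer nearest to $\xi\gamma^n$. For $0\le n\le T-d$, the integer $\sum p_ia_{n+i}$ has modulus less than $1$, so it vanishes. Let $\omega_0,\ldots,\omega_{d-1}$ be the basis dual to $1,\ldots,\gamma^{d-1}$ under the trace form, and put $\alpha:=\sum_{n<d}a_n\omega_n$. This satisfies the height bound, and the recurrence gives $a_n=\operatorname{Tr}(\alpha\gamma^n)$ for $0\le n\le T$.

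Denote the other embeddings of $\Q(\gamma)$ by subscripts $2,\ldots,d$. Then
\[
\Big|(\xi-\alpha)\gamma^n-\sum_{i=2}^d\alpha_i\gamma_i^n\Big|\le\eps_0,\qquad0\le n\le T.
\]
Inverting a Vandermonde matrix on the last $d$ values of $n$ gives $|\xi-\alpha|\gamma^T=O(1)$ and $|\alpha_i\gamma_i^T|=O(1)$. Also, $\alpha\gamma^{T-d+1}$ is an integer combination of the $\omega_n$, so $|\alpha\gamma^T|_v=O(1)$ at each fixed non-archimedean place $v$. If $\gamma$ is neither Pisot nor Salem, it has absolute value greater than $1$ at one of the other embeddings or at a non-archimedean place. Liouville's inequality for $\alpha$ at that place proves the last assertion.
\end{proof}

Now let $\beta$ be algebraic and let $\theta$ be resonant. By Lemma~\ref{l:read}, $\theta$ is readable on some $B_0$ with $\rmP(B_0)>0$. Consider the random subspace
\[
V(\omega):=\operatorname{span}_\Q\{\beta^j:j\in\Z,\ \sigma^j\omega\in B_0\}\subset\Q(\beta).
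\]
It is $\cT$-measurable, and $V\circ\sigma=\beta^{-1}V$. There are only countably many subspaces, so the law of $V$ is atomic and invariant under multiplication by $\beta$. By ergodicity it is carried by one finite orbit. Thus $\beta^rV=V$ almost surely for some $r\in\N$. Put
\[
\gamma:=\beta^r,\qquad B:=\{1\in V\}.
\]
Then $B\supset B_0$ and $\sigma^{-r}B=B$ up to null sets. Hence, almost surely, $\{m:\sigma^m\omega\in B\}$ contains a full residue class modulo $r$.

For $D\in\N$, let $B_D\subset B$ be the event that $D$ is an integer combination of the $\beta^j$ with $\sigma^j\omega\in B_0$. It is the countable union of the sets $\bigcap_i\sigma^{-j_i}B_0$ over all identities $D=\sum_ic_i\beta^{j_i}$ with $c_i\in\Z$. By Lemma~\ref{l:read}, $D\theta$ is readable on $B_D$. Moreover, $B_{n!}$ increases to $B$.

Let $\eps_0$ and $C$ be given by Lemma~\ref{l:pisot} for $\gamma$, and put $Q_0:=\lceil2/\eps_0\rceil$. Fix a large integer $A$, to be specified in terms of $\beta,q,r$ only. Then choose $D$ with
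\[
3rA\,\rmP(B\setminus B_D)\log Q_0\le h_\beta/4.
\]
For large $L$, apply Lemma~\ref{l:erase} to $D\theta$ and $B_D$, with $\Lambda=[L]$, $N=3rAL$ and $\eps=\min\{\eps_0/2,h_\beta/(12rA)\}$. On the $\cP_0$-measurable event $\sigma^{-m}(B\setminus B_D)$, redefine $z_m$ to be $D\theta\beta^mW_{[L]}\bmod1$, rounded to a multiple of $1/Q_0$. We obtain a vector $z$ with
\[
H(z\mid\cP_0)\le h_\beta L/2+K,\qquad\|D\theta\beta^mW_{[L]}-z_m\|\le\eps_0/2\ \text{ on }\sigma^{-m}B\quad(L<m\le N).
\]
On the other hand,
\[
H(W_{[L]}\mid\cP_0)\ge H(W_{[L]})-\big(H(X_{[L]})-hL\big)\ge h_\beta L-o(L).
\]
Choose a $\cP_0$-measurable $\rho\in[r]$ with $\sigma^{L+\rho}\omega\in B$. For all large $L$ we have $H(W_{[L]}\mid z,\rho)>0$. So two different values $W,W'$ of $W_{[L]}$ occur with positive probability together with the same value of $(z,\rho)$. For this value of $\rho$, put $\Delta_L:=\beta^{L+\rho}(W-W')$. Then $\Delta_L\ne0$ is a polynomial in $\beta$ of degree less than $L+r$, with integer coefficients of modulus less than $q$, and
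\[
\|D\theta\Delta_L\gamma^n\|\le\eps_0,\qquad0\le n\le AL.
\]

Apply Lemma~\ref{l:pisot} to $\xi_L:=D\theta\Delta_L$ with $T=AL$. Call the resulting number $\alpha_L$, and put $\theta_L:=\alpha_L/(D\Delta_L)\in\Q(\beta)$. By the height inequalities there is $C_1$, depending only on $\beta,q,r$, such that for all sufficiently large $L$,
\[
\log(2+|\xi_L|)\le C_1L,\qquad\hgt\theta_L\le C_1L,\qquad|\theta-\theta_L|\le\mathrm e^{C_1L}\gamma^{-AL}.
\]
Here $D$ and $\theta$ affect only how large $L$ must be. If $\theta_L\ne\theta_{L+1}$, then Liouville's inequality gives $|\theta_L-\theta_{L+1}|\ge\mathrm e^{-C_2L}$, where $C_2$ also depends only on $\beta,q,r$.

We take $A$ with $A\log\gamma>C_1+C_2$ and $A>CC_1$. The first condition makes $\theta_L$ eventually constant, and hence equal to $\theta$. So $\theta\in\Q(\beta)$, and $\alpha_L\ne0$ for large $L$. The second condition and the last assertion of Lemma~\ref{l:pisot} show that $\gamma$ is a Pisot or Salem number.\qed

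\subsection{Proof of Proposition~\ref{p:res} for transcendental $\beta$}

Suppose that $\beta$ is transcendental and that $\theta$ is resonant, hence readable on some $B$ with $\rmP(B)>0$. We will derive incompatible upper and lower bounds for the entropy of a sum with independent digits. The first step is a covering argument of Erd\H os--Kahane type; see \cite{PSS}.

\begin{lemma}\label{l:cover}
Let $k\in\N$ and $\eps>0$. Take $k$ copies of the process which share the digits of index at most $0$ and are conditionally independent given these. Let $W^1_\Lambda,\ldots,W^k_\Lambda$ be the corresponding sums. There is $K$ such that
\[
H\Big(\Big\lfloor\beta^N\sum_{i=1}^kW^i_\Lambda\Big\rfloor\,\Big|\,\cP_0\Big)\le|\Lambda|\log(\beta+1)+\eps N+Kb.
\]
\end{lemma}

\begin{proof}
By ergodicity, choose $J$ so that $J$ consecutive points of an orbit all avoid $B$ with probability at most $\eps/(2\log(\beta+1))$. Apply Lemma~\ref{l:erase} to each copy, with $t=\theta$ and accuracy $\min\{\eps,\beta^{-J}\}/(4k)$. The $k$ resulting vectors have total conditional entropy at most $\eps N/2+O(b)$. The set $S:=\{m\in\Lambda':\sigma^m\omega\in B\}$ is determined by the common past.

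Given the past and these vectors, $\theta\sum_iW^i_\Lambda$ lies in a known set $\mathcal Z$ of diameter $O(1)$ such that
\[
\|\beta^m(x-x')\|\le\beta^{-J}/2\qquad(x,x'\in\mathcal Z,\ m\in S).
\]
Let $n_m$ be the least number of closed intervals of length $\beta^{-m}/2$ which cover $\mathcal Z$. Then $n_0=O(1)$ and $n_m\le n_{m+1}\le(\beta+1)n_m$. If $m\in S$, then two points of $\mathcal Z$ at distance at most $\beta^{-m}/2$ are at distance at most $\beta^{-m-J}/2$. In that case $n_m=n_{m+1}=\cdots=n_{m+J}$.

It follows that $n_N\le n_0(\beta+1)^\nu$, where $\nu$ counts the $m\in\{0,\ldots,N-1\}$ for which $\{m-J+1,\ldots,m\}$ misses $S$. Finally,
\[
\E\nu\le|\Lambda|+J(b+1)+\frac{\eps N}{2\log(\beta+1)},
\]
and the integer part in the statement has $O(n_N)$ possible values.
\end{proof}

We next pass from the given process to independent digits, using the growth of entropy under convolution in the spirit of \cite{LMP}. Let $\zeta_1,\zeta_2,\ldots$ be IID and uniform on $[A]$, and put $Z_\Lambda:=\sum_{j\in\Lambda}\zeta_j\beta^{-j}$.

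\begin{lemma}\label{l:transfer}
For every $\delta\in(0,1)$ there is $C_\delta$ such that for every integer $A\ge2$ there is $K$ with
\[
H(\lfloor\beta^NZ_\Lambda\rfloor)\le|\Lambda|(\delta\log A+C_\delta)+\delta N+Kb.
\]
\end{lemma}

\begin{proof}
Since $h\ge h_\beta>0$, there is $p>0$ such that the event
\begin{equation}\label{e:free}
\max_x\rmP(X_j=x\mid\cP_{j-1})\le1-p
\end{equation}
has probability at least $2p$. Choose $n$ with $(1-p)^n\le\delta$, and let $k:=A^2$. Take $n$ independent families of $k$ copies as in Lemma~\ref{l:cover}, independent also of the $\zeta_j$. Let $\cQ$ be generated by the $n$ pasts, and let $U_j$ be the sum of the $j$th digits of all $nk$ copies. Constants $C$ below may depend on $\delta$, but not on $A$.

Fix $j\ge1$. In each family, the proportion of copies satisfying \eqref{e:free} has mean at least $2p$, so it is at least $p$ with probability at least $p$. Hence, with probability at least $1-\delta$, at least $pk$ of the $nk$ copies satisfy \eqref{e:free}. Given all digits of index less than $j$ in all copies, the $j$th digits are independent, and each has its conditional law given its own past.

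The Kolmogorov--Rogozin inequality \cite{Rogozin} says that a sum of $m$ independent integer-valued variables, whose atoms all have mass at most $1-p$, has atoms of mass $O((pm)^{-1/2})$. So with probability at least $1-\delta$, the conditional law of $U_j$ has atoms of mass at most $C/A$. The chain rule now gives
\[
H(U_\Lambda\mid\cQ)\ge|\Lambda|\big((1-\delta)\log A-C\big).
\]
Given $\cQ$, the variance of $U_j+\zeta_j$ is at most $(nq^2+1)A^2$. An integer-valued variable of variance $s^2$ has entropy at most $\frac12\log(2\pi\mathrm e(s^2+\frac1{12}))$. Therefore
\[
I(\zeta_\Lambda;U_\Lambda+\zeta_\Lambda\mid\cQ)=H(U_\Lambda+\zeta_\Lambda\mid\cQ)-H(U_\Lambda\mid\cQ)\le|\Lambda|(\delta\log A+C).
\]
The vector $U_\Lambda+\zeta_\Lambda$ and the $n$ integer parts in Lemma~\ref{l:cover} determine $\lfloor\beta^NZ_\Lambda\rfloor$ up to $n+1$ possibilities. Applying that lemma with $\eps=\delta/n$, we get
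\[
H(\lfloor\beta^NZ_\Lambda\rfloor\mid U_\Lambda+\zeta_\Lambda,\cQ)\le n|\Lambda|\log(\beta+1)+\delta N+Kb.
\]
Since $Z_\Lambda$ is a function of $\zeta_\Lambda$ and is independent of $\cQ$, adding the last two bounds proves the lemma.
\end{proof}

For a finitely supported real random variable $Z$ and $s\in\Z$, define
\[
v_Z(s):=\sup\rmP\big(\beta^{-s-1}<|Z-Z^*|\le\beta^{-s}\big),
\]
where the supremum is over exchangeable pairs $(Z,Z^*)$ with the given marginal law. Part (I) of the next lemma is a variant of \cite[Lemma~3.2]{OpenAI} and \cite[Theorem~1.3]{KK}, and its proof by random cuts is of the same kind as that in \cite{KK}. The use of such a quantity, added over independent blocks, is also due to those papers.

\begin{lemma}\label{l:pairs}
There is $C$, depending only on $\beta$, such that the following hold for finitely supported variables.
\begin{enumerate}
\item[{\rm(I)}] If $Z'$ is an independent copy of $Z$, then $H(Z\mid Z+Z')\le C\sum_sv_Z(s)$.
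\item[{\rm(II)}] $\sum_{s\le N}v_Z(s)\le C\big(1+H(\lfloor\beta^NZ\rfloor)\big)$.
\item[{\rm(III)}] If $Z=\sum_iZ_i$ is a finite independent sum, then $v_Z(s)\ge1-\prod_i(1-v_{Z_i}(s))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent, uniformly translated grids of spacing $\beta^{-s}$, $s\in\Z$. Let $\cC_s$ be the partition of $\R$ by all grids of index at most $s$, and let $\cC_s(x)$ be the cell containing $x$. Almost surely, the support of $Z$ lies in one cell for very negative $s$ and is separated into points for large $s$. Entropies below are computed for fixed grids and then averaged.

(I) We first show that for independent $Z_1,Z_2$,
\begin{equation}\label{e:cut}
\int_\R H(\one_{Z_1>x}\mid Z_1+Z_2)\,\dd x\le4\big(\E|Z_1-\E Z_1|+\E|Z_2-\E Z_2|\big).
\end{equation}
Assume that both means vanish, and let $x>0$. The event $\{Z_1>x,\ |Z_1+Z_2|\le x/2\}$ has probability at most $\rmP(Z_1>x)\rmP(Z_2<-x/2)$. An event of probability $p$ has entropy at most $2\sqrt p$. Hence
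\[
H(\one_{Z_1>x}\mid Z_1+Z_2)\le\rmP(|Z_1+Z_2|>x/2)\log2+2\sqrt{\rmP(Z_1>x)\rmP(Z_2<-x/2)}.
\]
The last term is at most $\rmP(Z_1>x)+\rmP(Z_2<-x/2)$. Integrating over $x>0$, and treating $x<0$ by reflection, bounds the left side of \eqref{e:cut} by $4\log2\,\E|Z_1+Z_2|+\E|Z_1|+2\E|Z_2|$. This proves \eqref{e:cut} with the constant $5$ in place of $4$, and only this weaker form is used below.

By the chain rule and symmetry,
\[
H(Z\mid Z+Z')\le2\sum_sH\big(\cC_{s+1}(Z)\mid\cC_s(Z),\cC_s(Z'),Z+Z'\big).
\]
Given $\cC_s(Z)$, the cell $\cC_{s+1}(Z)$ is determined by the indicators $\one_{Z>x}$ with $x$ in the grid of index $s+1$, which has intensity $\beta^{s+1}$. Given their cells, $Z$ and $Z'$ are still independent. Averaging over that grid and applying the integral bound conditionally, we see that the $s$th summand is at most $10\beta^{s+1}\E|Z-Z_s^*|$, where $Z_s^*$ is a conditionally independent copy of $Z$ given $\cC_s(Z)$. The pair $(Z,Z_s^*)$ is exchangeable and $|Z-Z^*_s|\le\beta^{-s}$, so
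\[
\E|Z-Z_s^*|\le\sum_{j\ge s}\beta^{-j}v_Z(j).
\]
Summing over $s$ proves (I).

(II) Two points whose distance lies in $(\beta^{-s-1},\beta^{-s}]$ share a cell of $\cC_{s-1}$ but not of $\cC_s$ with probability at least $c:=\beta^{-1}\prod_{j\ge1}(1-\beta^{-j})>0$. For an exchangeable pair, $Z$ is uniform on the set $\{Z,Z^*\}$ given this set. Conditioning on it yields
\[
H(\cC_s(Z)\mid\cC_{s-1}(Z))\ge c\,v_Z(s)\log2.
\]
The sum of the left side over $s\le N$ is $H(\cC_N(Z))$. An interval of length $\beta^{-N}$ contains on average $\beta/(\beta-1)$ cuts of $\cC_N$. Thus $H(\cC_N(Z))\le H(\lfloor\beta^NZ\rfloor)+\beta/(\beta-1)$.

(III) Take independent exchangeable pairs $(Z_i,Z_i^*)$. Form $Z^*$ by replacing $Z_i$ with $Z_i^*$ at the first index for which $|Z_i-Z_i^*|\in(\beta^{-s-1},\beta^{-s}]$, and let $Z^*=Z$ if there is none. This index depends only on the unordered pairs, so $(Z,Z^*)$ is exchangeable. The bound follows.
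\end{proof}

We can now finish the proof. For $a,\ell\in\N$, set $A:=2^{a+1}$ and $L:=a\ell$, and write $Z:=Z_{[\ell]}$ and $v:=v_Z$. Since $\beta$ is transcendental, $H(Z)=\ell\log A$. The sum $Z+Z'$ takes at most $(2A)^\ell$ values, so
\[
H(Z\mid Z+Z')=2H(Z)-H(Z+Z')\ge\ell\log(A/2)=L\log2.
\]
By Lemma~\ref{l:pairs}(I), $\sum_sv(s)\ge cL$, where $c>0$ depends only on $\beta$. Let $v$ be supported in $[-s_0,s_0]$.

For large $b$, put $N:=2bL$. Choose independent positions $p_i$, uniform on $\{2iL,\ldots,2iL+L-1\}$ for $0\le i<b$, and let $\Lambda:=\bigcup_i(p_i+[\ell])$. For fixed positions, $Z_\Lambda$ is a sum of independent copies of $Z$ scaled by the factors $\beta^{-p_i}$. Let $\bar v(m)$ be the average of $v_{Z_\Lambda}(m)$ over the positions. By Lemma~\ref{l:pairs}(III),
\[
\bar v(m)\ge1-\mathrm e^{-S_m},\qquad S_m:=\frac1L\sum_{i=0}^{b-1}\sum_{j=0}^{L-1}v(m-2iL-j).
\]
For $s_0\le m<N-s_0$ we have $S_m+S_{m-L}=L^{-1}\sum_sv(s)\ge c$, and therefore $\bar v(m)+\bar v(m-L)\ge1-\mathrm e^{-c/2}$. Sum over $m$ and apply Lemma~\ref{l:pairs}(II). For some choice of the positions,
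\[
H(\lfloor\beta^NZ_\Lambda\rfloor)\ge c_1(N-2s_0)-1,
\]
where $c_1>0$ depends only on $\beta$.

Compare this with Lemma~\ref{l:transfer}, noting that $|\Lambda|=N/(2a)$. Dividing by $N$ and letting $b\to\infty$ gives
\[
c_1\le\frac{\delta(a+1)\log2+C_\delta}{2a}+\delta+\frac K{2a\ell},
\]
with $K$ independent of $\ell$. Let $\ell\to\infty$, then $a\to\infty$, and finally $\delta\to0$. We obtain $c_1\le0$, a contradiction. Hence no resonant number exists when $\beta$ is transcendental.\qed

\subsection{Proofs of Theorem~\ref{t:base}(I) and Theorem~\ref{t:large}}

In the next two lemmas, the process is still ergodic with $h_\beta>0$.

\begin{lemma}\label{l:atoms}
The conditional law of $X$ given $\cP_0$ is almost surely non-atomic.
\end{lemma}

\begin{proof}
Let $a:=\max_y\rmP(X=y\mid\cP_0)$. For $n\ge0$ we have $a\circ\sigma^n=\max_y\rmP(X=y\mid\cP_n)$, so $a\le\E[a\circ\sigma\mid\cP_0]$. Comparing means gives equality, and comparing $L^2$ norms then gives $a=a\circ\sigma$. By ergodicity $a$ is constant.

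Suppose that $a>0$, and let $y$ be the least point at which the maximum is attained. It is $\cP_0$-measurable. The martingale $\rmP(X=y\mid\cP_n)$ is bounded by $a$ and converges to $\one_{X=y}$, so $a=1$. Then $\phi\equiv1$ and every nonzero real number is resonant, contrary to Proposition~\ref{p:res}.
\end{proof}

\begin{lemma}\label{l:split}
If $\liminf_k\phi(t_k)>0$, then there are $R\ge0$, resonant numbers $\theta_1,\ldots,\theta_R$ and integers $n_{k,i}\ge0$ such that, along a subsequence,
\[
t_k=\sum_{i=1}^R\theta_i\beta^{n_{k,i}}+O(1).
\]
\end{lemma}

\begin{proof}
Put $\delta:=\liminf_k\phi(t_k)$. If $t_k$ is bounded, take $R=0$. Otherwise pass to a subsequence with
\[
t_k=\theta\beta^{n_k}+s_k,\qquad n_k\to\infty,\quad1\le|\theta|\le\beta,\quad s_k=o(\beta^{n_k}).
\]
For fixed $K$ and large $k$ we have $\phi(t_k)\le\phi(t_k\beta^{K-n_k})$, and the right side tends to $\phi(\theta\beta^K)$. So $\theta$ is resonant. We claim that
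\begin{equation}\label{e:factor}
\|g_{t_k}-g_{s_k}\,g_{\theta\beta^{n_k}}\|_{L^2}\to0.
\end{equation}
Fix $K$ and put $m:=n_k-K$. The variable $e(s_kX)$ differs uniformly by $o(1)$ from the $\cP_m$-measurable variable $e(s_kW_{[m]})$. Hence
\[
g_{t_k}=\E\Big[e(s_kW_{[m]})\,\E[e(\theta\beta^{n_k}X)\mid\cP_m]\,\Big|\,\cP_0\Big]+o(1).
\]
By \eqref{e:cond} and \eqref{e:pyth}, the inner conditional expectation is within $(\phi(\theta\beta^K)-\phi_\infty(\theta))^{1/2}$ of $g_{\theta\beta^{n_k}}$ in $L^2$. Letting $k\to\infty$ and then $K\to\infty$ proves \eqref{e:factor}.

In particular $\liminf_k\phi(s_k)\ge\delta$, and if $s_k$ is unbounded we can repeat the step with $s_k$. To see that this stops, let $\kappa:=\max_{1\le|t|\le\beta}|g_t|$. By Lemma~\ref{l:atoms}, $\kappa<1$ almost surely. By \eqref{e:cond}, $|g_{\theta\beta^n}|\le\E[\kappa\circ\sigma^n\mid\cP_0]$ for $1\le|\theta|\le\beta$ and $n\ge0$. If $R$ steps can be performed, then \eqref{e:factor} and the inequalities of H\"older and Jensen give
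\[
\delta\le\liminf_k\E\prod_{i=1}^R|g_{\theta_i\beta^{n_{k,i}}}|^2\le\E\kappa^{2R}.
\]
This fails for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:base}(I)]
For an ergodic process, Proposition~\ref{p:res} shows that there is no resonant number. By Lemma~\ref{l:split}, $\phi(t)\to0$ as $|t|\to\infty$, and so $f(t)\to0$. The general case follows by dominated convergence over the ergodic components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large}]
We first show that
\begin{equation}\label{e:seq}
w_\beta(Dt_k)\to\infty\text{ for every }D\in\N\quad\Longrightarrow\quad f(2\pi t_k)\to0.
\end{equation}
By dominated convergence we may assume ergodicity. If $f(2\pi t_k)\not\to0$, then a subsequence has the form given in Lemma~\ref{l:split}. If $R\ge1$, Proposition~\ref{p:res} shows that $\beta$ is algebraic and that all $\theta_i$ lie in $\Q(\beta)$. So some $D\in\N$ satisfies $D\theta_i\in\Z[\beta]$ for all $i$. If $R=0$, take $D=1$. In both cases $w_\beta(Dt_k)$ is bounded along the subsequence. This proves \eqref{e:seq}.

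If the theorem failed for some $\delta$, there would be $t_k$ with $|f(2\pi t_k)|\ge\delta$ and $w_\beta(k!\,t_k)>k\cdot k!$. For $a\in\N$ we have $w_\beta(at)\le a(w_\beta(t)+1)$. Hence $w_\beta(Dt_k)\ge k-1$ for $k\ge D$, which contradicts \eqref{e:seq}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:base}(II)}

We choose the digits so that their sums at the conjugates of modulus $1$ stay bounded. Conditions of this type appear in the work of Lindenstrauss and Schmidt \cite{LS}. We use the theorem of B\'ar\'any and Grinberg \cite{BaGr}: any finite sequence of vectors of norm at most $1$ in an $n$-dimensional real normed space can be given signs so that all partial sums have norm at most $2n$.

Let $\gamma=\beta^r$ be a Pisot or Salem number of degree $d$, with other conjugates $\gamma_2,\ldots,\gamma_d$. Choose $C\ge16d+2$ such that $C\ge(1-|\gamma_i|)^{-1}$ whenever $|\gamma_i|<1$. By Minkowski's theorem there is a nonzero $\theta\in\Z[\gamma]$ whose other conjugates satisfy $\sum_{i\ge2}|\theta_i|\le1/(20C)$. Choose $L$ so large that $\Gamma:=\gamma^L$ satisfies $\Gamma>2$ and $|\theta|/(\Gamma-1)\le1/20$. Let $\Sigma$ be the subshift of all $s\in\{-1,1\}^\Z$ such that
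\begin{equation}\label{e:bounded}
\Big|\sum_{j=a+1}^bs_j\gamma_i^{L(b-j)}\Big|\le C\qquad(a<b,\ 2\le i\le d).
\end{equation}

The subshift $\Sigma$ has positive topological entropy. Indeed, \eqref{e:bounded} is automatic when $|\gamma_i|<1$. Let $x_j$ be the vector of the numbers $\gamma_i^{-Lj}$ with $|\gamma_i|=1$, with the maximum norm. Given any signs $\tau_j$, apply the B\'ar\'any--Grinberg theorem to the vectors $(x_{2j}+\tau_jx_{2j+1})/2$. By compactness we get $s\in\{-1,1\}^\Z$ with $s_{2j}s_{2j+1}=\tau_j$ for all $j$, for which all sums of $s_jx_j$ over intervals have norm at most $16d+2$. Thus $(\Sigma,\sigma^2)$ factors onto a full shift on two symbols.

By the variational principle, there is a stationary ergodic process $\{s_j\}$ in $\Sigma$ with positive entropy. Put $Z:=\sum_{j\ge1}s_j\Gamma^{-j}$. The trace of $\theta\sum_{j=1}^ns_j\Gamma^{n-j}$ is an integer, so \eqref{e:bounded} gives
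\[
\|\theta\Gamma^nZ\|\le C\sum_{i\ge2}|\theta_i|+\frac{|\theta|}{\Gamma-1}\le\frac1{10}.
\]
Hence $\operatorname{Re}\E\,e(\theta\Gamma^nZ)\ge\cos(\pi/5)$ for all $n\ge1$, and the law of $Z$ is not Rajchman.

Let $\tau$ be independent of $\{s_j\}$ and uniform on $\{0,\ldots,rL-1\}$. Set $X_{rLj-\tau}:=(1+s_j)/2$ for $j\in\Z$, and let all other digits be $0$. This process is a factor of a tower of constant height over $\{s_j\}$, so it is stationary and ergodic. As $\Gamma>2$, the pair $(\tau,W_{[rLn]})$ determines $s_1,\ldots,s_n$, and therefore $h_\beta>0$.

On $\{\tau=0\}$ we have $X=Z/2+1/(2(\Gamma-1))$. So a non-Rajchman measure is absolutely continuous with respect to $\dd F$. The Rajchman property passes to absolutely continuous measures, as one sees by approximating the density in $L^1(\dd F)$ by trigonometric polynomials. Thus $\dd F$ is not Rajchman.\qed

\subsection{Proofs of Theorem~\ref{t:integer} and Corollary~\ref{c:JR}}

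\begin{proof}[Proof of Theorem~\ref{t:integer}]
If (I) holds, then Theorem~\ref{t:large} gives $\hat\mu(ac_n)\to0$ for every nonzero integer $a$, which is (II). Clearly (II) implies (III).

Suppose that (I) fails, so that $w_q(Dc_n)\le R$ for some $D,R\in\N$ and infinitely many $n$. Take $\beta=q$ and IID digits in $\{0,1\}$ with $\rmP(X_1=1)=1/(4\pi R)$. For every $j\ge0$ we have $\E\|q^jX\|\le\E X\le1/(4\pi R)$. So for these $n$,
\[
|1-\E\,e(Dc_nX)|\le2\pi\,\E\|Dc_nX\|\le1/2.
\]
The law $\mu$ of $DX\bmod1$ is a finite-to-one factor of the law of $X$. It is therefore $T_q$-invariant and ergodic, with positive entropy. Since $|\hat\mu(c_n)|\ge1/2$ infinitely often, (III) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:JR}]
We use the $S$-unit theorem \cite{Evertse}: if $G$ is a finitely generated subgroup of $\Q^*$, then $x_1+\cdots+x_R=1$ has only finitely many solutions in $G^R$ with no vanishing subsum.

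Fix $D$ and $R$, and suppose that $w_q(Dp^n)=R$. In a shortest representation $Dp^n=\sum_{i=1}^R\pm q^{n_i}$ no subsum vanishes. Divide by $Dp^n$, and let $G$ be generated by $-1,D,p,q$. Then $q^{n_1}p^{-n}$ belongs to a finite set. By multiplicative independence, this leaves finitely many $n$. Hence $w_q(Dp^n)\to\infty$, and (I) follows from Theorem~\ref{t:integer}.

In (II), the set $Y$ has positive topological entropy, so it carries an ergodic measure $\mu$ of positive entropy. By (I), every open arc has positive $T_{p^n}\mu$-measure for all large $n$, and hence meets $T_{p^n}(Y)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:zero}}

(I) In the compact space of stationary laws on $\{0,1\}^\Z$, the laws of periodic orbits are dense and the ergodic laws form a dense $G_\delta$ set \cite{Partha}. For a periodic law, $f$ is almost periodic, so $\limsup_{t\to\infty}|f(t)|=1$. Thus the open sets $\{\sup_{t>n}|f(t)|>1/2\}$ are dense.

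Continuity of $F$ is a $G_\delta$ condition, because the mass of the largest atom is upper semicontinuous. It is also dense. Indeed, flip each digit independently with a small positive probability. Given the original digits, $X$ is then a sum of independent variables whose largest atoms have product zero, and such a sum is non-atomic by L\'evy's theorem. Baire's theorem completes the proof.

(II) Let $\beta$ be a Pisot number with other conjugates $\beta_2,\ldots,\beta_d$. For $\alpha\in\Z[\beta]$ with other conjugates $\alpha_i$, define the bounded real random variable
\[
U(\alpha):=\alpha X-\sum_{i=2}^d\alpha_i\sum_{j\le0}X_j\beta_i^{-j}.
\]
The trace of $\alpha\beta^nW_{[n]}$ is an integer, so $\|\alpha\beta^nX-U(\alpha)\circ\sigma^n\|\to0$ uniformly. If $\dd F$ is Rajchman, then $\E\,e(U(\alpha))=0$ for all $\alpha\ne0$. Hence the vector $(U(1),U(\beta),\ldots,U(\beta^{d-1}))$ is uniform modulo $\Z^d$. It therefore has a compactly supported density bounded by $1$. By Vandermonde inversion, $X$ is a nonzero linear function of this vector, and so $X$ has a bounded density.

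If $\beta$ is not a Pisot number, take IID digits in $\{0,1\}$ with $0<H(X_1)<\log\beta$. Then $\dd F$ has dimension less than $1$ and is singular. It is Rajchman by Salem's theorem, which holds for all non-degenerate IID binary digits \cite{Salem,Bremont}.\qed

\end{document}
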